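\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\let\Re\undefined
\let\Im\undefined
\DeclareMathOperator{\Re}{\mathrm{Re}}
\DeclareMathOperator{\Im}{\mathrm{Im}}
\DeclareMathOperator{\tr}{\mathrm{tr}}
\DeclareMathOperator{\diag}{\mathrm{diag}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}

\begin{document}

\title[And\^o's inequality for numerical ranges]{A trace-class realization, admissible sets and And\^o's inequality for numerical ranges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a two-variable Crouzeix inequality: there is an absolute constant $K$ such that
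$\|p(A,B)\|\le K\sup_{W(A)\times W(B)}|p|$
for all commuting Hilbert-space operators $A,B$ and all polynomials $p$, where $W$ denotes the numerical range. The main tool is a realization formula on the bidisk in which the two variables interact through an operator of controlled trace. We combine it with an extremal choice of weight and a decomposition of convex domains according to curvature.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Crouzeix \cite{Cr07} showed that the numerical range $W(A)$ of an operator $A$ is a spectral set for $A$ up to an absolute constant, and Crouzeix and Palencia \cite{CP17} lowered the constant to $1+\sqrt2$. For $2\times2$ matrices, Mashreghi, Moucha, O'Loughlin, Ransford and Roth \cite{MMORR25} derived the sharp constant $2$ from qualitative properties of conformal maps, with a view to wider generalizations. The one-variable problem has since been settled. The constant $2$ was obtained in general by Jin \cite{Ji26} and by Lorist and Schwenninger \cite{LS26}, and for matrix-valued polynomials in \cite{OA26}.

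These theorems are the counterparts for numerical ranges of von Neumann's inequality. Our purpose is to prove the counterpart of And\^o's inequality \cite{An63}. We show that there is an absolute constant $K$ such that
\begin{equation}\label{E:main}
\|p(A,B)\|\le K\sup\bigl\{|p(z,w)|:z\in W(A),\ w\in W(B)\bigr\}
\end{equation}
for every polynomial $p$ and every pair of commuting operators $A,B$ (Theorem~\ref{T:main}). The closest earlier result is that of Crouzeix and Kressner \cite{CK20}, who treated operators acting on different factors of a tensor product. In that case the one-variable theorem can be applied twice. For general commuting pairs one-variable bounds are not enough: Pisier \cite{Pi98} found two commuting operators, each similar to a contraction, that are not jointly polynomially bounded. As far as we know, \eqref{E:main} is new even when both numerical ranges are disks.

The proof has three steps. In \S\ref{S:real} we express a bounded function on the bidisk through two operator-valued functions of one variable with positive real part, together with a trace estimate. In \S\ref{S:adm} we deduce that, on certain product sets, every bounded holomorphic function is uniformly close to one whose value at the operators is under control. In \S\ref{S:convex} we cut an arbitrary convex domain into such sets. The steps are put together in \S\ref{S:nr}.

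Throughout, $m$ is normalized Lebesgue measure on the unit circle $\TT$, and $\|\cdot\|_r$ is the norm of the Hardy space $H^r(\DD^2)$. We write $\CC_+$ for the open right half-plane and $\Re X$ for $(X+X^*)/2$. The letter $C$ denotes absolute constants, which may change from line to line.


\section{A trace-class realization}\label{S:real}

We begin with the realization formula.

\begin{theorem}\label{T:real}
Let $p$ be a polynomial in two variables with $\|p\|_\infty\le1/2$. Then there exist holomorphic functions on $\DD$, whose values are operators on $\ell^2\oplus\CC$ of the form
\[
M_1=\begin{pmatrix}G_1&2b\\0&1\end{pmatrix},
\qquad
M_2=\begin{pmatrix}G_2&0\\2d&1\end{pmatrix},
\]
such that:
\begin{enumerate}[\normalfont(i)]
\item $\Re M_1\ge0$ and $\Re M_2\ge0$ on $\DD$;
\item $p(z,w)=2d(w)\bigl(I+G_1(z)G_2(w)\bigr)^{-1}b(z)$ for all $z,w\in\DD$;
\item $G_1(0)=I$, $G_2(0)\ge0$ and $\tr G_2(0)\le\|p\|_2^2/2$.
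\end{enumerate}
\end{theorem}

Realizations on the bidisk go back to Agler \cite{Ag90}. The idea of obtaining them by a Fej\'er--Riesz factorization in one of the variables appears in work of Kummert \cite{Ku89} and of Geronimo and Woerdeman \cite{GW04}. What matters to us is (iii), where the bound is independent of the degree of $p$.

\begin{proof}[Proof of Theorem~\ref{T:real}]
Let $S$ be the unilateral shift on $\ell^2$, let $e_0$ be the first basis vector, and put $P(w):=p(S^*,w)$. Then $\|P(w)\|\le1/2$ for $|w|\le1$. By the operator Fej\'er--Riesz theorem \cite{Ro68}, there is an outer operator polynomial $F$ with
\[
F^*F=I-P^*P\quad\text{on }\TT.
\]
Since $F$ is outer and $F^*F\ge3/4$, multiplication by $F$ is an isomorphism of $H^2(\ell^2)$ onto $H^2(\mathcal M)$ for some closed subspace $\mathcal M$, which we identify with $\ell^2$. The inverse commutes with the shift, so it is multiplication by a bounded holomorphic function. Thus $F(w)$ is invertible for $|w|\le1$, and so is $F_+:=e_0e_0^*+SFS^*$.

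As $P$ commutes with $S^*$, on $\TT$ we have
\[
\|F_+x\|^2=\|x\|^2-\|S^*Px\|^2=\|Fx\|^2+|e_0^*Px|^2\quad(x\in\ell^2).
\]
Let $O$ be the unitary factor in the polar decomposition of $F(0)F_+(0)^{-1}$, and define
\[
\Theta:=O^*FF_+^{-1},\qquad c:=e_0^*PF_+^{-1},\qquad V:=SO.
\]
Then $\Theta(0)\ge0$. Also $\Theta^*\Theta+c^*c=I$ on $\TT$, and hence $\Theta^*\Theta+c^*c\le I$ on $\DD$. The vector $x_z:=(1,z,z^2,\dots)$ satisfies $S^*x_z=zx_z$, so $v:=F_+(w)x_z$ satisfies $v=e_0+zV\Theta(w)v$ and $c(w)v=p(z,w)$. Therefore
\begin{equation}\label{E:scatter}
p(z,w)=c(w)\bigl(I-zV\Theta(w)\bigr)^{-1}e_0.
\end{equation}

Next we take Cayley transforms. By Harnack's inequality, $\Re(I+\Theta(w))$ is bounded below for each $w\in\DD$, so we may define
\begin{align*}
G_1(z)&:=(I+zV)(I-zV)^{-1},& b(z)&:=(I-zV)^{-1}e_0,\\
G_2&:=(I-\Theta)(I+\Theta)^{-1},& d&:=c(I+\Theta)^{-1}.
\end{align*}
The inequalities $I-|z|^2VV^*\ge e_0e_0^*$ and $I-\Theta^*\Theta\ge c^*c$ give $\Re G_1\ge bb^*$ and $\Re G_2\ge d^*d$, which is (i). Part (ii) follows from \eqref{E:scatter} and the identity
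\[
(I-zV)(I+G_1G_2)(I+\Theta)=2(I-zV\Theta).
\]

It remains to estimate the trace. For $w\in\TT$,
\[
\|c(w)\|^2\le\frac43\|P(w)^*e_0\|^2=\frac43\int_\TT|p(\zeta,w)|^2\,dm(\zeta)\le\frac13.
\]
Since $\Theta^{-1}$ is holomorphic near $\overline\DD$, the mean value property and the Cauchy--Schwarz inequality yield
\[
\Theta(0)^{-2}\le\int_\TT(\Theta^*\Theta)^{-1}\,dm=\int_\TT(I-c^*c)^{-1}\,dm\le I+\frac32\int_\TT c^*c\,dm.
\]
Thus $\tr(\Theta(0)^{-2}-I)\le2\|p\|_2^2$. As $0\le(1-t)/(1+t)\le(t^{-2}-1)/4$ for $0<t\le1$, we obtain (iii).
\end{proof}


\section{Admissible sets}\label{S:adm}

Let $T=(T_1,T_2)$ be a pair of commuting Hilbert-space operators with spectra in $\DD$. If $F=\sum F_{jk}z^jw^k$ is holomorphic on $\DD^2$, with scalar or operator values, we put $F(T):=\sum F_{jk}\otimes T_1^jT_2^k$. This calculus is multiplicative, and it is continuous for locally uniform convergence.

We call $F$ \emph{$T$-accretive} if $\Re F\ge0$ on $\DD^2$ and $\Re F(T)\ge0$. For functions of one variable, \emph{$T_j$-accretive} is defined likewise. This property is preserved by sums, by locally uniform limits, by $F\mapsto D^*FD$ for constant $D$, by $F\mapsto F(\tau+F)^{-1}$ for $\tau>0$, and by inversion when $F$ is everywhere invertible.

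Suppose that $U:\DD^2\to\CC_+$ is $T$-accretive. Then the Cayley transform of $U(T)$ is a contraction. By the matrix-valued von Neumann inequality \cite{Pa02}, every holomorphic matrix-valued function $\Phi$ on $\CC_+$ satisfies
\begin{equation}\label{E:vN}
\|(\Phi\circ U)(T)\|\le\sup_{\CC_+}\|\Phi\|,
\end{equation}
and $\Phi\circ U$ is $T$-accretive if $\Re\Phi\ge0$.

For $a\in\DD$ and $\sigma\in\TT$, let $h_{a,\sigma}$ be the M\"obius map of $\DD$ onto $\CC_+$ that takes $a$ to $1$ and $\sigma$ to $\infty$. Up to an imaginary constant,
\begin{equation}\label{E:kernel}
h_{a,\sigma}(\zeta)=\frac{|\sigma-a|^2}{1-|a|^2}\cdot\frac{\sigma+\zeta}{\sigma-\zeta}.
\end{equation}
A set $E\subset\DD$ is \emph{$\eta$-admissible} for $T_j$ if there is a point $a\in E$ such that, for each $\sigma\in\TT$, some scalar $T_j$-accretive function $\tilde h_\sigma$ satisfies
\[
|\tilde h_\sigma-h_{a,\sigma}|\le\eta\quad\text{on }E.
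\]
For example, if $T_j$ is a contraction, then $\DD$ is $0$-admissible.

The following approximation theorem is the heart of the paper.

\begin{theorem}\label{T:adm}
There is an absolute constant $C_0$, and for each $\epsilon>0$ a number $\eta=\eta(\epsilon)>0$, with the following property. If $E_j$ is $\eta$-admissible for $T_j$ $(j=1,2)$, and if $f\in H^\infty(\DD^2)$ with $\|f\|_\infty\le1$, then there exists $q\in H^\infty(\DD^2)$ such that
\[
\|q\|_\infty\le C_0,\qquad\|q(T)\|\le C_0,\qquad|f-q|\le\epsilon\ \text{ on }E_1\times E_2.
\]
\end{theorem}

We first prove a weaker statement, in which the approximation may fail on a set that is detected by a small $T$-accretive function.

\begin{lemma}\label{L:exceptional}
For each $\delta\in(0,1]$ there exists $\eta>0$, depending only on $\delta$, with the following property. Let $E_j$ be finite and $\eta$-admissible for $T_j$, with $a=0$, and let $\|f\|_\infty\le1$. Then there exist $q\in H^\infty(\DD^2)$ and a scalar $T$-accretive function $\theta$ such that:
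\begin{enumerate}[\normalfont(i)]
\item $\|q\|_\infty\le4$ and $\|q(T)\|\le4$;
\item $\Re\theta\le1$ on $\DD^2$, and $0\le\theta(0)\le\delta\|f\|_2^2$;
\item $|f-q|\le2\delta+25\Re\theta$ on $E_1\times E_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tau:=365/\delta$ and $\eta:=\delta/(1728\tau^2)$. The Fej\'er means of $f$ converge to $f$ on the finite set $E_1\times E_2$ and increase neither of its norms. So it is enough to treat polynomials $f$, with $\delta$ in place of $2\delta$ in (iii).

We start by writing $f$ as an entry of an inverse matrix. Apply Theorem~\ref{T:real} to $p:=f/2$. On $\ell^2\oplus\CC\oplus\ell^2\oplus\CC$, let
\[
\Pi:=\diag(0,1,0,1),\qquad Q:=I-\Pi,\qquad D:=\diag(I,1,G_2(0)^{1/2},1),
\]
and let $J(x,\alpha,y,\beta):=(-y,0,x,0)$. Then $J^*=-J$ and $J^2=-Q$. Define
\[
Z(z,w):=\bigl(M_1(z)\oplus M_2(w)\bigr)+\Pi+J.
\]
Put $e:=(0,1,0,0)$ and $e':=(0,0,0,1)$. The equation $Z(x,\alpha,y,\beta)=e$ says that $\alpha=1/2$, $x=-G_2y$, $(I+G_1G_2)y=b$ and $\beta=-dy$. We check below that $Z$ is invertible, so this gives
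\begin{equation}\label{E:entry}
f=-4\langle Z^{-1}e,e'\rangle.
\end{equation}
Since $\Re M_j(0)\ge0$, we have $\|b(0)\|\le1$ and $d(0)=d_0G_2(0)^{1/2}$ with $\|d_0\|\le1$. Hence $\Re M_1(0)\oplus\Re M_2(0)\le2D^2$, and
\begin{equation}\label{E:origin}
Z(0)=DN_0D+J,\qquad
N_0:=\begin{pmatrix}I&2b(0)\\0&2\end{pmatrix}\oplus\begin{pmatrix}I&0\\2d_0&2\end{pmatrix},
\end{equation}
where $\|N_0\|\le3$ and $\Re N_0\ge1/3$.

Next we perturb $Z$ to make it $T$-accretive. By the Herglotz theorem, there is a positive operator measure $\beta_j$ of total mass $\Re M_j(0)$ such that
\[
M_j=i\Im M_j(0)+\int_\TT h_{0,\sigma}\,d\beta_j(\sigma).
\]
Partition $\TT$ into finitely many arcs $I_k$, with points $\sigma_k\in I_k$, so that $|h_{0,\sigma}-h_{0,\sigma_k}|\le\eta$ on $E_j$ for all $\sigma\in I_k$. Then
\[
\tilde M_j:=i\Im M_j(0)+\sum_k(\tilde h_{\sigma_k}+\eta)\beta_j(I_k)
\]
is $T_j$-accretive, and $\Re\tilde M_j\ge\eta\Re M_j(0)$ on $\DD$. Let $\tilde Z:=(\tilde M_1\oplus\tilde M_2)+\Pi+J$. On $E_j$ the integrand has changed by at most $3\eta$. So at each point of $E_1\times E_2$ we have $|\langle(\tilde Z-Z)v,v'\rangle|\le6\eta\|Dv\|\|Dv'\|$ for all $v,v'$, that is,
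\begin{equation}\label{E:perturb}
\tilde Z-Z=D\Delta D\quad\text{with}\quad\|\Delta\|\le6\eta.
\end{equation}

At every point of $\DD^2$, the first diagonal block $L:=\tilde M_1+\diag(0,1)$ of $\tilde Z$ has real part at least $\eta/3$. Its Schur complement
\[
\tilde M_2+\diag(0,1)+\diag(I,0)L^{-1}\diag(I,0)
\]
then also has real part bounded below. Thus $\tilde Z$ is invertible throughout $\DD^2$. The same argument applies to $Z$, by Harnack's inequality. We define
\[
X:=D\tilde Z^{-1}D,\qquad q:=-4\langle Xe,e'\rangle.
\]
The function $X$ is $T$-accretive. From $\Re\tilde Z\ge\Pi=D\Pi D$ we get
\begin{equation}\label{E:ports}
X^*\Pi X\le\Re X\quad\text{and}\quad X\Pi X^*\le\Re X.
\end{equation}
Compressing by $\Pi$ gives $\|\Pi X\Pi\|^2\le\|\Pi X\Pi\|$, so $|q|\le4$. Since $\Re\tilde Z(T)\ge\Pi\otimes I$, the same reasoning gives $\|q(T)\|\le4$. This proves (i).

Now we construct $\theta$. Let $X_1:=QXQ$ and $Y:=X_1(\tau+X_1)^{-1}$. Then $Y$ is $T$-accretive, and
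\begin{equation}\label{E:ReY}
\Re Y=(\tau+X_1^*)^{-1}\bigl(\tau\Re X_1+X_1^*X_1\bigr)(\tau+X_1)^{-1}\ge Y^*Y.
\end{equation}
Consider these operators at the origin. By \eqref{E:origin} and \eqref{E:perturb}, $\tilde Z=DND+J$ there, with $\|N\|\le4$ and $\Re N\ge1/4$. Hence $\Re X=X^*(\Re N)X$, which implies $\|X\|\le4$. Multiplying the identity $I=\tilde Z^{-1}(DND+J)$ by $D$ on the left and by $JD$ on the right, we find that $XQ=(XN-I)DJD$. By Theorem~\ref{T:real}(iii), the Hilbert--Schmidt norm of this operator satisfies
\[
\|X(0)Q\|_{\mathrm{HS}}^2\le17^2\cdot2\tr G_2(0)\le73\|f\|_2^2.
\]
As $\|(\tau+X_1)^{-1}\|\le1/\tau$, it follows from \eqref{E:ReY} that
\[
\tr\Re Y(0)\le(4\tau^{-1}+\tau^{-2})\|X(0)Q\|_{\mathrm{HS}}^2\le\delta\|f\|_2^2.
\]
Take an orthonormal basis $(v_k)$ and define
\[
g:=\sum_k\bigl(\langle Yv_k,v_k\rangle-i\Im\langle Y(0)v_k,v_k\rangle\bigr),
\qquad\theta:=\frac g{1+g}.
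\]
The terms have non-negative real part, and their values at the origin are non-negative and summable. So the series converges locally uniformly. Thus $g$ and $\theta$ are $T$-accretive, $\Re g=\tr\Re Y$, and (ii) holds.

Lastly, fix a point of $E_1\times E_2$. If $\Re\theta\ge1/5$ there, then (iii) follows from $|f-q|\le5$. Otherwise $\Re g\le1/4$, because $\Re\theta\ge\Re g/(1+\Re g)$. Then \eqref{E:ReY} gives $\|Y\|\le1/2$, so $X_1=\tau Y(I-Y)^{-1}$ has norm at most $\tau$. By \eqref{E:ports}, $\|X\|\le\tau+2\|X\|^{1/2}$, whence $\|X\|\le6\tau$. By \eqref{E:perturb}, the operator $X_0:=DZ^{-1}D$ satisfies $X_0=X+X_0\Delta X$. Since $\|\Delta X\|\le1/2$, we have $\|X_0\|\le12\tau$. Now \eqref{E:entry} shows that
\[
|f-q|\le4\|X_0\Delta X\|\le1728\eta\tau^2=\delta.\qedhere
\]
\end{proof}

To remove the exceptional set, we shall cut $f$ into pieces along the level sets of a weight. Analytic decompositions of unity of this kind are familiar from Bourgain's work on the disk algebra \cite{Bo84}. For $\lambda\in\CC_+$, put $\rho(\lambda):=\min(|\lambda|,1/|\lambda|)$ and
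\[
u(\lambda):=\frac\lambda{(1+\lambda)^2},\qquad
\varphi(\lambda):=\frac{c}{u(\lambda)^2}\int_1^2u(\lambda/t)^5\,\frac{dt}t,
\]
where $1/c:=\int_0^\infty u(t)^5\,dt/t$. Then, with an absolute constant $C_1$,
\begin{equation}\label{E:unity}
\rho/4\le|u|\le\rho,\qquad|\varphi|\le C_1\rho^3,\qquad
\sum_{k\in\ZZ}u(2^{-k}\lambda)^2\varphi(2^{-k}\lambda)=1.
\end{equation}
The last identity is clear for $\lambda>0$, and extends by analytic continuation. We shall also use the standard operator inequality
\begin{equation}\label{E:rowcol}
\Bigl\|\sum S_kQ_kS_k\Bigr\|\le\Bigl\|\sum S_kS_k^*\Bigr\|^{1/2}\Bigl\|\sum S_k^*S_k\Bigr\|^{1/2}\sup_k\|Q_k\|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{T:adm}]
After applying a disk automorphism in each variable, we may suppose that both base points are $0$. The functions $q$ with $\|q\|_\infty\le C_0$ and $\|q(T)\|\le C_0$ form a convex set, compact for locally uniform convergence. By compactness we may assume that $E_1,E_2$ are finite. By the Hahn--Banach theorem it then suffices, given a probability measure $\mu$ on $E_1\times E_2$, to find such a $q$ with $\int|f-q|\,d\mu\le\epsilon$.

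First we choose the weight. Let $\mathcal U$ be the cone of scalar $T$-accretive functions $U\in H^4(\DD^2)$ such that $|\Im U|\le\Re U$. By Montel's theorem, $\int\log|U|\,d\mu$ attains a maximum on $\{U\in\mathcal U:\|U\|_4\le1\}$. Let $U$ be a maximizer. Comparison with the constant $1$ shows that $U\not\equiv0$, so $U$ takes values in $\CC_+$. If $U'\in\mathcal U$, then $(U+U')/(1+\|U'\|_4)$ is a competitor. Also $|U+U'|^2\ge|U|^2+|U'|^2$, because the arguments differ by at most $\pi/2$. Therefore
\begin{equation}\label{E:extremal}
\int\log\bigl(1+|U'/U|^2\bigr)\,d\mu\le2\|U'\|_4\quad(U'\in\mathcal U).
\end{equation}

Let $\delta\in(0,1]$, and let $\eta$ be as in Lemma~\ref{L:exceptional}. For $k\in\ZZ$, write $u_k,\varphi_k,\rho_k$ for the compositions of $u,\varphi,\rho$ with $2^{-k}U$. Apply the lemma to $f\varphi_k/C_1$ to obtain $q_k$ and $\theta_k$, and set
\[
q:=C_1\sum_{k\in\ZZ}u_k^2q_k.
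\]
The series $\sum\rho(2^{-k}\lambda)^2$ converges locally uniformly on $\CC_+$, and its sum is bounded. Applying \eqref{E:vN} to rows and columns, and then \eqref{E:rowcol}, we see that $\|q\|_\infty$ and $\|q(T)\|$ are at most an absolute constant $C_0$.

Now consider $\Theta:=\sum_k4^k\theta_k$. We have $\theta_k(0)\le\delta\int_{\TT^2}\rho_k^6$, and $\sum_k2^{rk}\rho_k^6\le C|U|^r$ for $r=2,4$. Hence
\[
\sum_k4^k\theta_k(0)\le C\delta\quad\text{and}\quad\sum_k16^k\theta_k(0)\le C\delta.
\]
By the first estimate, the series for $\Theta$ converges locally uniformly, so $\Theta$ is $T$-accretive. Since $0\le\Re\theta_k\le1$,
\[
(\Re\Theta)^2\le2\sum_k4^k\Re\theta_k\sum_{j\le k}4^j=\frac83\sum_k16^k\Re\theta_k.
\]
So, by the second estimate, the mean of $(\Re\Theta)^2$ over each torus $r\TT^2$ is at most $C\delta$. The mean of $(\Im\Theta)^2$ is no larger, because $\Theta(0)^2\ge0$. Thus $\Theta^{1/2}\in\mathcal U$ and $\|\Theta^{1/2}\|_4\le C\delta^{1/4}$. Writing $s:=|\Theta|^{1/2}/|U|$, we deduce from \eqref{E:extremal} that
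\[
\int\min(1,s)^2\,d\mu\le2\int\log(1+s^2)\,d\mu\le C\delta^{1/4}.
\]

Finally, $\Re\theta_k\le\min(1,4^{-k}|\Theta|)\le\min(1,2^{-k}|U|s)$. Together with \eqref{E:unity} and Lemma~\ref{L:exceptional}(iii), this shows that, on $E_1\times E_2$,
\[
|f-q|\le C\sum_k\rho_k^2\bigl(\delta+\min(1,2^{-k}|U|s)\bigr)\le C\delta+C\min(1,s).
\]
Hence $\int|f-q|\,d\mu\le C\delta^{1/8}$. This is at most $\epsilon$ for a suitable $\delta$ depending only on $\epsilon$.
\end{proof}


\section{Convex domains}\label{S:convex}

Let $A_1,A_2$ be commuting bounded operators on a Hilbert space, with numerical ranges $W(A_j):=\{\langle A_jx,x\rangle:\|x\|=1\}$. Let $\psi_j$ be holomorphic and univalent near $\overline\DD$, and suppose that $\psi_j(\DD)$ is convex and contains the closure of $W(A_j)$. In this section $T_j:=\psi_j^{-1}(A_j)$. These operators commute and have spectra in $\DD$.

We need the matrix-valued Crouzeix--Palencia theorem \cite{CP17}, in the form
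\begin{equation}\label{E:CP}
\|\Phi(T_j)\|\le(1+\sqrt2)\sup_\DD\|\Phi\|
\end{equation}
for holomorphic matrix-valued $\Phi$ on $\DD$. (A detailed proof for matrices is given in \cite[\S2]{CK20}. The case of operators follows by polynomial approximation and compression to finite-dimensional subspaces.)

The disk itself need not be $\eta$-admissible for small $\eta$. The next result allows us to localize to sets that are.

\begin{theorem}\label{T:convex}
Let $\epsilon,\eta>0$. There is a countable family of functions $\gamma_\nu\in H^\infty(\DD)$, closed sets $\Gamma_\nu\subset\TT$ and radii $r_\nu<1$ such that:
\begin{enumerate}[\normalfont(i)]
\item $\sum_\nu|\gamma_\nu|^2$ converges locally uniformly on $\DD$, with sum at most $C$;
\item $\sum_{\{\nu:\,\xi\notin\Gamma_\nu\}}|\gamma_\nu(\xi)|^2\le\epsilon$ for almost every $\xi\in\TT$;
\item each set $\{r\xi:r_\nu\le r<1,\ \xi\in\Gamma_\nu\}$ is empty or $\eta$-admissible for $T_1$;
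\item every $f\in H^\infty(\DD^2)$ with $\|f\|_\infty\le1$ can be written as
\[
f(z,w)=f_*(z,w)+\sum_\nu\gamma_\nu(z)^2f_\nu(z,w),
\]
where $\|f_\nu\|_\infty\le C$ and $\|f_*(T)\|\le C(\epsilon,\eta)$.
\end{enumerate}
Here $C$ is absolute, and $C(\epsilon,\eta)$ depends only on $\epsilon$ and $\eta$.
\end{theorem}

We write $\psi:=\psi_1$, and measure the curvature of the boundary by the continuous function
\[
\kappa(\xi):=1+\sup\Bigl\{\Bigl|\frac{\psi''(\zeta)}{\psi'(\zeta)}\Bigr|:\zeta\in\DD,\ |\zeta-\xi|\le2(1-|\zeta|)\Bigr\}\quad(\xi\in\TT).
\]
The proof of the theorem uses two lemmas. The first produces admissible sets from supporting half-planes.

\begin{lemma}\label{L:osculate}
Let $M,N\ge1$, and let $\Gamma\subset\TT$ be a non-empty closed set of diameter at most $2M/N$, on which $\kappa\le\Lambda$. If $\Lambda M/N\le10^{-4}$, then
\[
E:=\{r\xi:1-1/N\le r<1,\ \xi\in\Gamma\}
\]
is $(C\Lambda M^2/N)$-admissible for $T_1$.
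\end{lemma}

\begin{proof}
Note that $\Lambda\ge1$, and that $\overline E$ has diameter at most $R:=3M/N$. For $\xi\in\Gamma$, define
\[
\ell_\xi(\zeta):=\frac{\psi(\xi)-\psi(\zeta)}{\xi\psi'(\xi)},\qquad
\chi_\xi:=\xi\,\frac{2-\ell_\xi}{2+\ell_\xi}.
\]
As $\xi\psi'(\xi)$ is an outward normal to the convex domain $\psi(\DD)\supset W(A_1)$, the function $\ell_\xi$ is $T_1$-accretive, with values in $\CC_+$. Hence $h_{a,\sigma}\circ\chi_\xi$ is $T_1$-accretive for all $a$ and $\sigma$.

We claim that
\begin{equation}\label{E:osculate}
|\chi_\xi(\zeta)-\zeta|\le74\Lambda|\zeta-\xi|^2\quad(\xi\in\Gamma,\ \zeta\in E).
\end{equation}
Write $\zeta=r\xi'$ and $t:=|\zeta-\xi|$, so that $1-r\le t\le R$ and $|\xi-\xi'|\le2t$. The polygonal path with vertices $\xi$, $(1-2t)\xi$, $(1-2t)\xi'$, $\zeta$ has length at most $6t$. It lies in the two regions that define $\kappa(\xi)$ and $\kappa(\xi')$. So along this path $|\psi''/\psi'|\le\Lambda$, and hence $|\psi'/\psi'(\xi)-1|\le12\Lambda t$. Integration gives
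\[
|\ell_\xi(\zeta)-(1-\overline\xi\zeta)|\le72\Lambda t^2,
\]
and in particular $|\ell_\xi(\zeta)|\le2t$. Since $(2-\ell)/(2+\ell)=1-\ell+\ell^2/(2+\ell)$, the claim follows.

Fix $a\in E$ with $|a|=1-1/N$. Given $\sigma\in\TT$, let $\xi$ be a point of $\Gamma$ nearest to $\sigma$. For $\zeta=r\xi'\in E$ we have $|\sigma-\xi|\le|\sigma-\xi'|\le2|\sigma-\zeta|$, so $|\zeta-\xi|\le3|\sigma-\zeta|$. Using \eqref{E:osculate} and $|\sigma-a|\le|\sigma-\zeta|+R$, we obtain
\[
|\sigma-\chi_\xi(\zeta)|\ge\tfrac12|\sigma-\zeta|
\quad\text{and}\quad
|\sigma-a||\zeta-\xi|\le4R|\sigma-\zeta|.
\]
Thus, by \eqref{E:kernel},
\[
|h_{a,\sigma}(\chi_\xi(\zeta))-h_{a,\sigma}(\zeta)|
=\frac{|\sigma-a|^2}{1-|a|^2}\cdot\frac{2|\chi_\xi(\zeta)-\zeta|}{|\sigma-\zeta||\sigma-\chi_\xi(\zeta)|}
\le CN\Lambda R^2,
\]
and we may take $\tilde h_\sigma:=h_{a,\sigma}\circ\chi_\xi$.
\end{proof}

The second lemma is a known factorization argument; see \cite[\S2]{Ha25} and the references there.

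\begin{lemma}\label{L:band}
If $f(z,w)=\sum_{k=l}^nf_k(w)z^k$ belongs to $H^\infty(\DD^2)$, then
\[
\|f(T)\|\le C\Bigl(\frac{n+1}{l+1}\Bigr)^{1/2}\|f\|_\infty.
\]
\end{lemma}

\begin{proof}
Let $\alpha(z):=(l+1)^{-1}\sum_0^lz^k$ and $\beta(z):=\sum_0^nz^k$. The coefficient of $z^k$ in $\alpha\beta$ equals $1$ for $l\le k\le n$, so
\[
f(T)=\int_\TT\alpha(\overline\sigma T_1)f(\sigma,T_2)\beta(\overline\sigma T_1)\,dm(\sigma).
\]
By \eqref{E:CP}, $\|f(\sigma,T_2)\|\le C\|f\|_\infty$ and $\|T_1^k\|\le C$. For unit vectors $x,y$, Parseval's identity gives
\[
\int_\TT\|\beta(\overline\sigma T_1)x\|^2\,dm\le C(n+1),\qquad
\int_\TT\|\alpha(\overline\sigma T_1)^*y\|^2\,dm\le\frac C{l+1}.
\]
Now apply the Cauchy--Schwarz inequality to $\langle f(T)x,y\rangle$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:convex}]
Since $\psi(\DD)$ is convex, $1+\zeta\psi''(\zeta)/\psi'(\zeta)$ has positive real part \cite[Theorem~2.11]{Du83}. As it equals $1$ at the origin, its nontangential maximal function has weak-$L^1$ norm at most $C$, by the maximal theorems for Poisson integrals and their conjugates \cite[\S I.5 and \S III.2]{Ga07}. Moreover $|\psi''/\psi'|\le4$ for $|\zeta|\le1/2$. Therefore $m\{\kappa>t\}\le C/t$ for all $t>0$, and so $\int_I\kappa^{1/2}\,dm\le Cm(I)^{1/2}$ for every arc $I$. Define
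\[
U(\zeta):=\int_\TT\frac{\sigma+\zeta}{\sigma-\zeta}\,\kappa(\sigma)^{1/2}\,dm(\sigma).
\]
Then $\Re U\ge1$, and $|U|^2\ge\kappa$ almost everywhere on $\TT$. Splitting the integral dyadically according to the size of $|\sigma-\zeta|$, we get
\begin{equation}\label{E:growth}
|U(\zeta)|\le C(1-|\zeta|)^{-1/2}.
\end{equation}

Let $M\ge1$, and let $L\ge2$ be a power of $2$; both will be chosen shortly. For $k\in\ZZ$, put $u_k:=u(2^{-k}U)$, $\varphi_k:=\varphi(2^{-k}U)$ and $N=N_k:=L\max(1,4^k)$. The indices $\nu$ are the pairs $(k,\omega)$ with $\omega^{N}=1$. For such a pair, set
\[
s_\nu(z):=\frac1N\sum_{j=0}^{N-1}(\overline\omega z)^j,\qquad
\gamma_\nu:=u_ks_\nu,\qquad r_\nu:=1-\frac1N,
\]
\[
\Gamma_\nu:=\{\xi\in\TT:|\xi-\omega|\le M/N,\ \kappa(\xi)\le4^kM\}.
\]
For fixed $k$, summation over the $N$th roots of unity gives
\begin{equation}\label{E:roots}
\sum_\omega|s_\nu(z)|^2\le1\quad\text{and}\quad\sum_\omega\overline\omega s_\nu(z)^2=z^{N-1}\qquad(|z|\le1).
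\end{equation}
Part (i) follows from this and \eqref{E:unity}.

For $\xi\in\TT$ we have $|s_\nu(\xi)|\le2/(N|\xi-\omega|)$. So, for each $k$, the sum of $|s_\nu(\xi)|^2$ over the roots with $|\xi-\omega|>M/N$ is at most $C/M$. Also $|u_k(\xi)|^2\le4^k/\kappa(\xi)$ almost everywhere, so the sum of $|u_k(\xi)|^2$ over those $k$ with $\kappa(\xi)>4^kM$ is at most $C/M$. Thus (ii) holds for a suitable $M$ depending only on $\epsilon$.

Next we apply Lemma~\ref{L:osculate} with $\Lambda:=4^kM\le MN/L$. If $L\ge10^4M^2$, then the non-empty sets in (iii) are $(CM^3/L)$-admissible. Thus (iii) holds for a suitable $L$ depending only on $\epsilon$ and $\eta$.

To prove (iv), let $V_n$ be the de la Vall\'ee Poussin operator in the variable $z$. It fixes $z^j$ for $j\le n$, annihilates $z^j$ for $j\ge2n$, and is convolution with a kernel of $L^1$-norm at most $3$. Hence
\[
\varphi_kf=V_{N_k}(\varphi_kf)+z^{N_k-1}g_k,\qquad\|g_k\|_\infty\le C.
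\]
By \eqref{E:unity} and \eqref{E:roots}, the required decomposition holds with
\[
f_\nu:=\overline\omega g_k\quad\text{and}\quad f_*:=\sum_ku_k^2V_{N_k}(\varphi_kf).
\]
In view of \eqref{E:rowcol} and \eqref{E:CP}, it remains to bound $\|(V_{N_k}(\varphi_kf))(T)\|$ independently of $k$.

The function $V_{N_k}(\varphi_kf)$ is the sum of $V_1(\varphi_kf)$ and the functions
\[
P_j:=(V_{2^j}-V_{2^{j-1}})(\varphi_kf)\quad(1\le j\le\log_2N_k).
\]
Each $P_j$ involves only powers of $z$ between $2^{j-1}$ and $2^{j+1}$. Consequently $\|P_j\|_\infty$ is at most $16$ times the supremum of $|P_j|$ over $|z|=1-2^{-j}$, $w\in\DD$. By \eqref{E:unity} and \eqref{E:growth}, this supremum is at most $C\min(1,2^{j/2-k})$. Applying Lemma~\ref{L:band} to each piece, we conclude that
\[
\|(V_{N_k}(\varphi_kf))(T)\|\le C+C\sum_{j=1}^{\log_2N_k}\min(1,2^{j/2-k})\le C\log L.\qedhere
\]
\end{proof}


\section{Application to commuting pairs}\label{S:nr}

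We can now prove the inequality announced in the introduction.

\begin{theorem}\label{T:main}
There is an absolute constant $K$ such that, if $A,B$ are commuting bounded operators on a complex Hilbert space, and $f$ is a scalar function holomorphic near the closure of $W(A)\times W(B)$, then
\[
\|f(A,B)\|\le K\sup_{W(A)\times W(B)}|f|.
\]
\end{theorem}

\begin{proof}
Put $A_1:=A$ and $A_2:=B$. Take a Riemann map of $\DD$ onto a small convex neighbourhood of the closure of $W(A_j)$, and precompose it with $\zeta\mapsto r\zeta$, where $r<1$ is close to $1$. The image is still convex \cite[Theorem~2.11]{Du83}, so we obtain $\psi_j$ and $T_j$ as in \S\ref{S:convex}. Since the neighbourhoods can be made arbitrarily small, it suffices to find an absolute bound for
\[
K_T:=\sup\{\|f(T)\|:f\in H^\infty(\DD^2),\ \|f\|_\infty\le1\}.
\]
This number is finite, because the spectra of $T_1,T_2$ lie in $\DD$.

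Let $\epsilon>0$, let $\eta=\eta(\epsilon)$ be given by Theorem~\ref{T:adm}, and let $\|f\|_\infty\le1$. Apply Theorem~\ref{T:convex} to $f$. Then apply it to each $f_\nu$ with the variables interchanged, denoting the second family by $\gamma'_\lambda$, $\Gamma'_\lambda$, $r'_\lambda$. This gives
\[
f=f_{**}+\sum_{\nu,\lambda}\gamma_\nu(z)^2\gamma'_\lambda(w)^2f_{\nu\lambda},\qquad\|f_{\nu\lambda}\|_\infty\le C,
\]
where $f_{**}:=f_*+\sum_\nu\gamma_\nu^2(f_\nu)_*$. By \eqref{E:rowcol} and \eqref{E:CP}, $\|f_{**}(T)\|$ is at most a constant $C(\epsilon)$ depending only on $\epsilon$.

By Theorems~\ref{T:adm} and~\ref{T:convex}(iii), there are functions $q_{\nu\lambda}$ with $\|q_{\nu\lambda}\|_\infty\le C$ and $\|q_{\nu\lambda}(T)\|\le C$, whose radial limits satisfy
\[
|f_{\nu\lambda}-q_{\nu\lambda}|\le C\epsilon\quad\text{almost everywhere on }\Gamma_\nu\times\Gamma'_\lambda.
\]
(If this set is empty, take $q_{\nu\lambda}:=0$.) Put
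\[
q:=\sum_{\nu,\lambda}\gamma_\nu(z)^2\gamma'_\lambda(w)^2q_{\nu\lambda}.
\]
Using \eqref{E:rowcol} and \eqref{E:CP} once in each variable, we get $\|q(T)\|\le C$.

By Theorem~\ref{T:convex}(i) and (ii), almost everywhere on $\TT^2$ we have
\[
\sum_{\nu,\lambda}|\gamma_\nu(z)|^2|\gamma'_\lambda(w)|^2|f_{\nu\lambda}-q_{\nu\lambda}|\le C\epsilon.
\]
So every finite partial sum of the series for $f-f_{**}-q$ has $H^\infty$-norm at most $C\epsilon$, and the same is true of its locally uniform limit. Taking the supremum over $f$, we arrive at
\[
K_T\le C(\epsilon)+C+C\epsilon K_T.
\]
The constants $C$ do not depend on $\epsilon$. Choosing $\epsilon$ so that $C\epsilon=1/2$, we obtain an absolute bound for $K_T$.
\end{proof}

\begin{corollary}\label{C:main}
Let $A,B$ be commuting bounded operators on a complex Hilbert space.
\begin{enumerate}[\normalfont(i)]
\item If $A$ and $B$ have numerical radius at most $1$, then $\|p(A,B)\|\le K\sup_{\DD^2}|p|$ for every polynomial $p$.
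\item For every polynomial $p$, the closure of $p(W(A)\times W(B))$ is a $K$-spectral set for $p(A,B)$. In particular, the closure of the product set $W(A)W(B)$ is a $K$-spectral set for $AB$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) is immediate. For (ii), apply Theorem~\ref{T:main} to $r\circ p$, where $r$ is a rational function with no poles in the set in question.
\end{proof}

\begin{remarks}
(i) Necessarily $K\ge4$, as observed in \cite{CK20}. Indeed, let $J$ be the nilpotent $2\times2$ Jordan block, and let $A:=J\otimes I$ and $B:=I\otimes J$. Both numerical ranges are disks of radius $1/2$ about $0$, while $\|AB\|=1$.

\medskip

(ii) In the same example, $W(AB)$ is a disk of radius $1/2$, whereas $W(A)W(B)$ is a disk of radius $1/4$. So Corollary~\ref{C:main}(ii) cannot be obtained by applying the one-variable theorem to $AB$.

\medskip

(iii) An operator of numerical radius at most $1$ is similar to a contraction. Pisier's example \cite{Pi98} shows that this weaker hypothesis on $A$ and $B$ would not give Corollary~\ref{C:main}(i) with any constant. In our proof, the additional information enters through Lemma~\ref{L:osculate}.
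\end{remarks}


\section{Concluding remarks}

The constant furnished by our argument is large, and we have not tried to compute it. We do not know whether the best constant in Theorem~\ref{T:main} is $4$.

Our result concerns scalar functions. For matrix-valued functions, the trace in Theorem~\ref{T:real}(iii) grows with the size of the matrices, so the method does not give a completely bounded version. It is also specific to two variables. An analogue of \eqref{E:main} for three operators would imply von Neumann's inequality up to a constant for three commuting contractions. That is a different problem, for which we refer to \cite{Ha25}.


\end{document}
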